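\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide,hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\la}{\lessapprox}
\newcommand{\s}{\langle s\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Ran}{Ran}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}

\title{Four-term trace asymptotics for localization operators: an Airy term beyond the area law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
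\sloppy

\begin{abstract}
We find the first four terms of $\Tr f(S_{cA,B})$ as $c\to\infty$, where $S_{A,B}$ is the time-frequency localization operator and $A,B\subset\R^d$, $d\ge2$, are smooth convex bodies with positive curvature. The class of functions $f$ includes all polynomials and the von Neumann entropy. After the terms of order $c^d$, $c^{d-1}\log c$ and $c^{d-1}$ comes a term of the fractional order $c^{d-5/3}$. Its coefficient is a curvature integral times a universal functional of the Airy kernel. For Fredholm determinants we express this functional through the Painlev\'e II equation and show that it is non-zero. In the plane, the term after the area law is therefore in general of order $c^{1/3}$ rather than constant.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Time-frequency localization operator}
Write $e(t)=e^{2\pi it}$ and $\hat f(\xi)=\int f(x)e(-x\cdot\xi)\,dx$. Let $P_A$ be multiplication by $1_A$ on $L^2(\R^d)$, let $Q_B$ be the Fourier multiplier with symbol $1_B$, and put
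\[
S_{A,B}=P_AQ_BP_A.
\]
Widom \cite{W82} conjectured a formula for $\Tr f(S_{cA,B})$ with a volume term of order $c^d$ and a boundary term of order $c^{d-1}\log c$. It was proved by Sobolev \cite{So}. For
\[
h(\lambda)=-\lambda\log\lambda-(1-\lambda)\log(1-\lambda)
\]
the trace is the entanglement entropy of a free Fermi gas, and the formula is the enhanced area law predicted in \cite{GK} and proved in \cite{LSS}.

Kulikov and Dam Larsen \cite{KDL} extended the two-term formula to very rough $f$ when one of the sets is a union of parallelepipeds. They also computed $\Tr S_{A,B}^2$ for unions of boxes, and posed the problem of finding further terms for general $f$. Part of their motivation was the proposal of Kitaev and Preskill \cite{KP} that for $d=2$ the constant term has a topological meaning.

Further terms are known in several other settings. For $d=1$ the constant term was found by Basor and Widom \cite{BW}. If $1_B$ is replaced by a smooth function, there is a complete expansion in integer powers of $c$ \cite{W85}. For two balls, Smith, Le Doussal, Majumdar and Schehr \cite{SLMS} derived the term of order $c^{d-1}$, at a physical level of rigour, by summing one-dimensional asymptotics over angular momenta. We show that for curved domains the next term is not an integer power of $c$.

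\subsection{Four-term asymptotics}
In this introduction $d\ge2$, and $A,B$ are bounded open convex sets whose boundaries are $C^\infty$ and have positive Gaussian curvature.

\begin{definition}
A function $f$ is admissible if it is continuous on $[0,1]$, holomorphic in $\mathbb C\setminus((-\infty,0]\cup[1,\infty))$, and in this domain satisfies $f(\lambda)=O(|\lambda|^{0.99})$ near $0$ and $f(\lambda)-f(1)=O(|1-\lambda|^{0.99})$ near $1$. We then write $g(\lambda)=f(\lambda)-f(1)\lambda$.
\end{definition}
Polynomials vanishing at $0$, the functions $\log(1+z\lambda)$ with $z>-1$, and $h$ are admissible.

Let $n(y)$ and $\nu(\eta)$ be the inner unit normals at $y\in\partial A$ and $\eta\in\partial B$, and put $\omega=n\cdot\nu$. Let $[y,y+v]$ be the chord of $A$ parallel to $\nu(\eta)$, and let $[\eta,\eta+w]$ be the chord of $B$ parallel to $n(y)$. Both chords degenerate on the \emph{glancing set}
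\[
\G=\{(y,\eta)\in\partial A\times\partial B:\omega=0\},
\]
a compact manifold of dimension $2d-3$. On $\G$, let $k_A$ be the normal curvature of $\partial A$ in the direction $\nu$, and $k_B$ that of $\partial B$ in the direction $n$. With integrals taken against surface measure on $\partial A\times\partial B$, define
\[
W_0=\frac14\iint|\omega|,\qquad W_1=\frac14\iint|\omega|\log|v\cdot w|,\qquad
\Gamma=\frac1{2\pi^{2/3}}\iint(k_Ak_B)^{2/3}\,\delta(\omega).
\]

The dependence on $f$ comes from two one-dimensional operators. Put $T_g(\kappa)=\Tr g(S_{[0,\kappa],[0,1]})$ and
\[
U(g)=\frac1{\pi^2}\int_0^1\frac{g(\lambda)\,d\lambda}{\lambda(1-\lambda)},\qquad
V(g)=\lim_{\kappa\to\infty}\big(T_g(\kappa)-U(g)\log\kappa\big).
\]
Let $K_\sigma$ be the operator on $L^2(\sigma,\infty)$ with the Airy kernel $\int_0^\infty\Ai(x+t)\Ai(y+t)\,dt$. Fix a smooth non-increasing function $\Theta$ with $\Theta(t)=1$ for $t\le\frac13$ and $\Theta(t)+\Theta(1-t)=1$, and put
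\begin{equation}\label{defA}
\A(g)=\lim_{\Sigma\to\infty}\int_\R\Theta\Big(\!-\frac\sigma\Sigma\Big)\Big[\Tr g(K_\sigma)-\frac{1_{\sigma<0}}2\Big(U(g)\log\frac{4|\sigma|^{3/2}}\pi+V(g)\Big)\Big]d\sigma .
\end{equation}

\begin{theorem}\label{main}
For every admissible $f$ the limits $V(g)$ and $\A(g)$ exist, and as $c\to\infty$
\begin{align*}
\Tr f(S_{cA,B})={}&c^d|A||B|f(1)+c^{d-1}\log c\;W_0U(g)+c^{d-1}\big(W_1U(g)+W_0V(g)\big)\\
&+c^{d-5/3}\,\Gamma\,\A(g)+o(c^{d-5/3}).
\end{align*}
\end{theorem}
The first two terms are Widom's formula.

\subsection{Determinants and area laws}
Put
\[
f_s(\lambda)=\log(1-\lambda+e^s\lambda)-s\lambda ,
\]
so that $\Tr f_s(S)=\log\det(1+(e^s-1)S)-s\Tr S$. The values $U(f_s)$ and $V(f_s)$ are classical and are recalled in \eqref{UV}. The new coefficient also has a closed form.

\begin{theorem}\label{painleve}
For $s\in\R$ let $y_s$ be the solution of the Painlev\'e II equation $y''=\sigma y-2(e^s-1)y^3$ with $y\sim\Ai$ at $+\infty$. Then
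\[
\A(f_s)=\frac34(e^s-1)^3\int_\R y_s(\sigma)^6\,d\sigma .
\]
Moreover, $\A(h)=\int_\R\A(f_s)\,\dfrac{ds}{4\sinh^2(s/2)}$.
\end{theorem}

So the fourth term of $\log\det(1+zS_{cA,B})$ is non-zero for every pair $A,B$ and every $z>-1$, $z\ne0$. Among polynomials it is absent for $\lambda^2$ and first appears in degree three.

\begin{corollary}\label{cumulant}
We have $\A(\lambda-\lambda^2)=0$, while for $S=S_{cA,B}$
\[
\Tr S(1-S)(1-2S)\sim\frac92\,\Gamma\,c^{d-5/3}\int_\R\Ai(\sigma)^6\,d\sigma .
\]
\end{corollary}
The left-hand side is the third cumulant of the number of fermions in $cA$.

If $d=2$ and $B$ is the unit disc, then $\Gamma=\pi^{-2/3}\int_{\partial A}k_A^{2/3}$. This is a multiple of the Lazutkin perimeter from the theory of billiards. Thus what remains of $\Tr f(S_{cA,B})$ after the area terms are removed is in general unbounded and is not a topological invariant. For the entropy, Theorem \ref{painleve} gives the universal constant $\A(h)$ as an explicit integral. Its integrand changes sign at $s=0$, and we have not decided whether $\A(h)\neq0$.

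\subsection{Proof strategy}
We reduce to a family of resolvents and split the trace with a partition of unity in phase space. Away from $\G$, a pair $(y,\eta)$ contributes as the one-dimensional operator of its two chords does. This is a quantitative form of the physical picture of a Fermi surface as a family of one-dimensional systems \cite{Sw}.

To see the fourth term, the relative error of this reduction must be $o(c^{-2/3})$. We obtain essentially $c^{-3/4}$. We start from a Whitney decomposition, as in \cite{KDL}, and refine it into anisotropic cells. On each cell we keep one of the two sets and replace the other by a slab. The model resolvent then solves the true equation except on a part of phase space where its mass is small, and the error in the trace is quadratic in that part.

Near $\G$ a parabolic rescaling makes the same estimate summable over dyadic scales down to $c^{-1/3}$. At that scale the sets become two parabolic regions, and the problem separates into Airy kernels. This mechanism is familiar from the theory of glancing hypersurfaces \cite{Me}. It also produces the correction of relative order $k^{-2/3}$ in scattering by a convex obstacle \cite{MT}.

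\section{Previous results on one-dimensional operators}

\begin{theorem}[\cite{BW}]\label{BW}
For fixed real $s$ we have $T_{f_s}(\kappa)=U(f_s)\log\kappa+V(f_s)+o(1)$. With $G$ denoting the Barnes function,
\begin{equation}\label{UV}
U(f_s)=\frac{s^2}{2\pi^2},\qquad V(f_s)=\frac{s^2}{2\pi^2}\log2\pi+2\log\Big(G\big(1+\tfrac{is}{2\pi}\big)G\big(1-\tfrac{is}{2\pi}\big)\Big).
\end{equation}
\end{theorem}

The Airy kernel on $\R$ is the spectral projection of $-\partial_x^2+x$ onto $(-\infty,0)$. The operator $K_\sigma$ is unitarily equivalent to the square of the Hankel operator on $L^2(0,\infty)$ with kernel $\Ai(x+y+\sigma)$. So $\Tr K_\sigma^{1/2}$ decays superexponentially as $\sigma\to+\infty$ and grows at most polynomially as $\sigma\to-\infty$. In the latter limit $\Tr K_\sigma=\frac2{3\pi}|\sigma|^{3/2}+O(|\sigma|^{-3/2})$.

The first statement below is due to Tracy and Widom \cite{TW}. The second is due to Bothner and Buckingham \cite{BB}, and we use it in the form given in \cite[Theorem 1.1]{CC}.

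\begin{theorem}\label{TW}
Let $s\in\R$ and $F(\sigma)=\log\det(1+(e^s-1)K_\sigma)$. Then $F''=(e^s-1)y_s^2$. As $\sigma\to-\infty$,
\[
F(\sigma)=\frac{2s}{3\pi}|\sigma|^{3/2}+\frac12\Big(U(f_s)\log\frac{4|\sigma|^{3/2}}{\pi}+V(f_s)\Big)+O\big(|\sigma|^{-3/2}\log|\sigma|\big).
\]
\end{theorem}

\section{Resolvents and one-dimensional estimates}

\subsection{Reduction to resolvents}
Put $\s=1+|s|$ and
\[
g_s(\lambda)=\partial_sf_s(\lambda)=\frac{e^s\lambda}{1-\lambda+e^s\lambda}-\lambda .
\]
For $|\Im s|\le1$ and $\lambda\in[0,1]$ we have $|f_s(\lambda)|+|g_s(\lambda)|\lesssim e^{|s|/2}\sqrt\lambda$.

\begin{lemma}\label{cauchy}
If $f$ is admissible and $0<\delta<1$, then $g=\int g_s\,d\mathfrak m(s)$ for a measure $\mathfrak m$ on the lines $\Im s=\pm\delta$ with $\int e^{0.98|s|}\,d|\mathfrak m|<\infty$.
\end{lemma}
\begin{proof}
The function $\tilde g(t)=g(1/(1+e^t))$ is holomorphic and $O(e^{-0.99|t|})$ for $|\Im t|\le\pi-\delta$. Integrating over the boundary of this strip gives
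\[
\tilde g(t)=\frac1{2\pi i}\oint\frac{\tilde g(z)\,dz}{1-e^{t-z}},\qquad\oint\tilde g(z)\,dz=0.
\]
For $z=s\pm i\pi$ and $\lambda=1/(1+e^t)$ the kernel equals $g_s(\lambda)+\lambda$.
\end{proof}

Our estimates will be proved for real $s$. To leave the real line we use the following fact, which is the three lines theorem for $\Phi(s)/\cosh(0.98s)$.

\begin{lemma}\label{three}
Let $H\ge1$ and $\epsilon>0$. Suppose that $\Phi$ is holomorphic and $O(H^ke^{0.98|s|})$ for $|\Im s|\le1$, and is $O(H^{l}e^{0.98|s|})$ on $\R$. Then $\Phi=O(H^{l+\epsilon}e^{0.98|s|})$ in a strip around $\R$ whose width depends only on $k,l,\epsilon$.
\end{lemma}

For two orthogonal projections $P,Q$ put
\[
Y=g_s(QP)=QP\,(g_s/\lambda)(PQP).
\]
Then $Y=QYP$ and $\|Y\|\lesssim e^{|s|/2}$. For real $s$ put
\[
\sP=2P-1,\quad\sQ=2Q-1,\quad r=-\tanh\frac s4,\quad M=\sP-r\sQ,\quad\gamma=\frac1{1-r^2}\asymp e^{|s|/2}.
\]
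Clearly $\|M^{-1}\|\le2\gamma$. The operator $M^2$ commutes with $P$, and on $\Ran P$ it equals $(1+r)^2(1+(e^s-1)PQP)$. Since $QMP=(1-r)QP$, we get
\begin{equation}\label{YM}
Y+QP=(1-r)QM^{-1}P.
\end{equation}
The term $QP$ is the right-hand side at $r=0$.

Let $M_0$ correspond to $P$ and another projection $Q_0$, and put $\Delta=Q-Q_0$. From $\sP+r=M+2rQ$ and the resolvent identity,
\begin{equation}\label{resolvent}
QM^{-1}-Q_0M_0^{-1}=(\sP+r)M_0^{-1}\Delta M^{-1}=(\sP+r)M_0^{-1}(\Delta+2r\Delta M^{-1}\Delta)M_0^{-1}.
\end{equation}

Finally, let $\Pi$ and $\Pi'$ be the orthogonal projections onto $e^{sP/2}\Ran Q$ and $e^{sQ/2}\Ran P$. Then
\begin{equation}\label{MPi}
M^{-1}=\gamma(\sP-r+2r\sP\Pi\sP)=\gamma(r\sQ-1+2\Pi').
\end{equation}
Indeed, $\varrho=(\sP-r)(\sP+r)^{-1}$ is a positive multiple of $e^{sP}$, and $Mu=\phi$ means $\varrho Qu+(1-Q)u=(\sP+r)^{-1}\phi$. Hence $\varrho^{1/2}Qu=\gamma^{1/2}\Pi\sP\phi$ and $u=(1-\varrho)Qu+(\sP+r)^{-1}\phi$, which is the first formula. The second follows in the same way by splitting $u=Pu+(1-P)u$ and using the weight $(1-r\sQ)(1+r\sQ)^{-1}$.

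\subsection{Case of two intervals}
We need estimates that are polynomial in $s$. Expansions of the determinant with growing $s$ were obtained by other methods in \cite{BDIK,Az}. We give a direct proof from the differential identities of \cite{JMMS}, since it also yields a pointwise bound.

\begin{lemma}\label{sine}
Let $s\in\R$, and let $P,Q$ correspond to two intervals whose lengths have product $\kappa$.
\begin{enumerate}
\item If $\kappa\ge C\s^2$, then $|\Pi(x,y)|\lesssim\s^6\min(N,|x-y|^{-1})$, where $N$ is the length of the frequency interval.
\item For all $\kappa>0$ we have $|T_{f_s}(\kappa)-U(f_s)\log\kappa-V(f_s)|\lesssim\s^6/\kappa$.
\end{enumerate}
\end{lemma}
\begin{proof}
By scaling we take the intervals $[-a,a]$ and $[-\frac12,\frac12]$, where $a=\kappa/2$. Put $z=e^s-1$ and $\varrho=1+z1_{[-a,a]}$. The kernel $k$ of $(1+zQP)^{-1}Q$ is the reproducing kernel of $\Ran Q$ in $L^2(\varrho)$, and $\Pi(x,y)=\sqrt{\varrho(x)\varrho(y)}\,k(x,y)$.

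Let $\kappa\ge C\s^2$. Each $x$ lies in a unit interval $I$ on which $\varrho$ is constant. Approximate $u\in\Ran Q$ on $I$ by its Taylor polynomial of degree less than $j$. For such polynomials $\sup_I|\cdot|\le j\|\cdot\|_{L^2(I)}$, so
\[
|u(x)|\le j\|u\|_{L^2(I)}+2j\frac{\pi^j}{j!}\|u\|_2 .
\]
Taking $j\asymp\s$ large enough gives $\varrho(x)k(x,x)\lesssim\s^2$. Letting $x\to a$ from both sides gives $|z|k(a,a)\lesssim\s^2$.

Put $E=(1+zQP)^{-1}e^{i\pi x}$, so that $E(-x)=\overline{E(x)}$. Commuting the resolvent with $x$ and with $\partial_x$, and differentiating it in $a$, we obtain
\begin{gather*}
\pi(x-y)k(x,y)=\Im\big(E(x)\overline{E(y)}\big),\\
E'=i\pi E+zk(\cdot,a)E(a)-zk(\cdot,-a)E(-a),\\
\partial_aE=-zk(\cdot,a)E(a)-zk(\cdot,-a)E(-a).
\end{gather*}
The first two identities imply
\begin{equation}\label{diag}
k(x,x)=|E(x)|^2+z(a-x)k(x,a)^2+z(a+x)k(x,-a)^2 .
\end{equation}
Put $p=z|E(a)|^2$, $q=zE(a)^2$ and $F(\kappa)=\log\det(1+zPQP)$. With primes now denoting $d/d\kappa$,
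\begin{equation}\label{pq}
F'=zk(a,a)=p+\frac{(\Im q)^2}{\pi^2\kappa},\qquad q'=i\pi q-\frac{2p\Im q}{\pi\kappa}.
\end{equation}
So $|p|\le C\s^2+p^2/\kappa$. Since $p$ is continuous in $s$ and vanishes at $s=0$, it follows that $|p|\lesssim\s^2$.

Consider the term $z(a-x)k(x,a)^2$ in \eqref{diag}. If $|x-a|\ge|p|$, its modulus is at most $|E(x)|^2/\pi^2$. Otherwise it is $O(\s^4k(x,x))$ by the Cauchy--Schwarz inequality. The last term of \eqref{diag} is treated likewise. Hence $\varrho|E|^2\lesssim\s^6$, which proves (1).

From \eqref{pq} and $|p|=|q|$ we get
\[
F''=-\frac{(\Im q)^2}{\pi^2\kappa^2}=-\frac{p^2-\Re q^2}{2\pi^2\kappa^2}.
\]
Since $F\sim s\kappa$, this gives $F'=s+O(\s^4/\kappa)$, and then $p^2=s^2+O(\s^6/\kappa)$. Also $q^2=(q^2)'/(2\pi i)+O(\s^6/\kappa)$. We integrate twice from infinity, treating $(q^2)'$ by parts, and take the constant from Theorem \ref{BW}. This proves (2) for $\kappa\ge C\s^2$. For smaller $\kappa$ it follows because $|F|$ is increasing.
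\end{proof}

Apply Lemma \ref{three} to the remainder in (2), differentiate in $s$ by Cauchy's estimate, and use Lemma \ref{cauchy}. We find that $V(g)$ exists for every admissible $f$, and that
\begin{equation}\label{Eg}
E_g(\kappa):=T_g(\kappa)-U(g)\log\kappa-V(g)=
\begin{cases}O(\kappa^{-0.7}),&\kappa\ge1,\\O(1+|\log\kappa|),&\kappa\le1.\end{cases}
\end{equation}
For $g=g_s$, with $s$ in a thin strip around $\R$, the constants are $O(e^{0.98|s|})$.

\subsection{Decay of the resolvent}
From here to the end of Section 5, $H$ is a large parameter and $R=H^\varepsilon$ with a small fixed $\varepsilon>0$. Unless stated otherwise, $s$ is real and $|s|\le4\log H$. We write $X\la X'$ if $X\lesssim R^CX'$. Exponents $C$ depend only on $d$, and never on $\varepsilon$. A quantity is \emph{negligible} if it is $O(H^{-k})$ for every $k$. A \emph{packet} is a function $\phi$ such that $\|x^j\partial^k\phi\|_2\le C_{jk}R^{C(1+|j|+|k|)}$ for all $j,k$.

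\begin{lemma}\label{decay}
Let $P=P_{[0,L]}$ and $Q=Q_{[0,N]}$, where $1\lesssim L\lesssim N$ and $LN\asymp H$. Let $\phi,\psi$ be packets on $\R$, possibly with values in a Hilbert space. If $u$ is $M^{-1}\phi$ or $M^{-1}P\phi$, then
\begin{equation}\label{point}
\|u\|_2\la\gamma,\qquad |u(t)|+|\hat u(t)|\la\gamma/|t|\quad\text{for }|t|\ge R^C.
\end{equation}
Replacing $N$ by $N'\asymp N$ changes $\langle Y\phi,\psi\rangle$ by $\la e^{|s|}|N-N'|/N^2$.
\end{lemma}
\begin{proof}
The bound on $u$ follows from the first formula in \eqref{MPi} and Lemma \ref{sine}. On the Fourier side $\Pi'$ is a projection of the same kind as $\Pi$. So the bound on $\hat u$ follows from the second formula in \eqref{MPi} and the identity
\begin{equation}\label{gain}
2M^{-1}P\phi=\phi+M^{-1}(1+r\sQ)\phi .
\end{equation}
For the last statement use \eqref{YM} and the first equality in \eqref{resolvent}. Here $\pm\Delta$ projects onto the frequencies between $N$ and $N'$, and \eqref{point} applies to the vectors on both sides of it.
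\end{proof}

\section{Case of one cell}

Write $x=(x_1,x')$, $\xi=(\xi_1,\xi')$, $D=\nabla/(2\pi i)$, and
\[
\Op_H(\chi)u(x)=\int\chi(x,\xi/H)\hat u(\xi)e(x\cdot\xi)\,d\xi,\qquad\Op=\Op_1 .
\]
Let $1\lesssim L\lesssim N$, $LN\asymp H$ and $\mu=L^{-1/2}$. Note that
\begin{equation}\label{34}
H^{-1}\lesssim\mu/N\lesssim H^{-3/4}.
\end{equation}
In this section $P=P_A$ and $Q=Q_B$, where the sets satisfy the following conditions for a fixed $\delta>0$.
\begin{itemize}
\item Over $|x'|<3\delta L$ we have $A=\{\alpha(x')<x_1<\alpha(x')+L\ell(x')\}$. Here $\alpha(0)=0$, $\nabla\alpha(0)=0$, $\ell(0)=1$, $\ell\asymp1$, and $|\nabla^k\alpha|+L|\nabla^k\ell|\le C_kL^{1-k}$.
\item $B\subset\{\xi_1>0\}$, and over $|\xi'|<\delta N$ we have $B=\{\beta_-(\xi')<\xi_1<\beta_+(\xi')\}$ with $\beta_-=O(|\xi'|^2/N)$ and $\beta_+=N+O(|\xi'|)$.
\end{itemize}
Let $Q_0$ act on each line $x'=\mathrm{const}$ as $Q_{[0,N/\ell(x')]}$, with $\ell=1$ for $|x'|\ge3\delta L$. Put $Y_0=g_s(Q_0P)$.

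We say that a derivative \emph{costs} $X$ if the $k$-th such derivatives are $O_k(X^k)$, with costs multiplying for mixed derivatives. A \emph{cell symbol} is a function
\[
\chi(x,\xi)=\chi_0(x_1,\mu x',\xi_1,\xi'/\mu)
\]
which vanishes for $|x'|\ge\delta L$. Here $\chi_0$ is bounded and supported in $|(x,\xi)|\le R^C$, its $\xi'$-derivatives cost $R^{-1}$, and its other derivatives cost $R^C$. A $\mu$-\emph{packet} is a function $\mu^{(d-1)/2}\phi_0(x_1,\mu x')$, with $\phi_0$ a packet, which vanishes for $|x'|\ge2\delta L$.

For a cell symbol, integration by parts in $\xi$ gives a cutoff $\varphi(x)$ such that $\Op(\chi)(1-\varphi)$ is negligible in trace norm and $\mu^{(d-1)/2}\varphi$ is a $\mu$-packet. With $e_\xi(x)=e(x\cdot\xi)$,
\begin{equation}\label{rankone}
\Op(\chi)\varphi=\int\langle\,\cdot\,,\varphi e_\xi\rangle\,\chi(\cdot,\xi)e_\xi\,d\xi .
\end{equation}
This is a superposition, of total mass $\la1$, of operators $\langle\cdot,\psi\rangle\phi$ with $\mu$-packets $\phi,\psi$. In particular $\|\Op(\chi)\|_1\la1$.

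\begin{proposition}\label{cell}
Let $\chi$ be a cell symbol of one of the following types:
\begin{enumerate}
\item[(a)] $\xi_1\gtrsim1$ on its support, and $x_1$-derivatives cost $R^{-1}$;
\item[(b)] $L\asymp1$, and $\chi$ does not depend on $x_1$ for $x\in A$;
\item[(c)] the cutoff $\varphi$ can be chosen with support in $A$.
\end{enumerate}
Then $|\Tr\Op(\chi)(Y-Y_0)|\la e^{|s|}H^{-3/4}$.
\end{proposition}

The conditions (a)--(c) save a factor $e^{|s|/2}$, which is needed for the entropy. The geometric part of the proof is the next lemma, in which $\Delta=Q-Q_0$.

\begin{lemma}\label{split}
Let $\phi$ be a $\mu$-packet, and let $u$ be $M_0^{-1}\phi$ or $M_0^{-1}P\phi$. Then $u=u'+u''$, where $\Delta u'$ is negligible and $\|u''\|_2\la\gamma(\mu/N)^{1/2}$.
\end{lemma}
\begin{proof}
On the cylinder $|x'|<3\delta L$ define the unitary operator
\[
Jf(x)=\ell^{-1/2}f\big((x_1-\alpha)/\ell,\,x'\big).
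\]
Its inverse preserves $\mu$-packets. Conjugation by $J$ turns $P$ and $Q_0$ into $P_{[0,L]}$ and $Q_{[0,N]}$, acting in $x_1$ only. We work in these coordinates until the last step. Thus $u_*=J^{-1}u$ satisfies \eqref{point} as an $L^2(dx')$-valued function.

Take a smooth Whitney partition of unity $\sum\theta_j$ on $\R\setminus\{0,N\}$. The support $I_j$ of $\theta_j$ has length $\delta_j$ comparable to its distance from $\{0,N\}$. Put $\xi_j=\max_{I_j}|\xi_1|$ and $u_j=\theta_j(D_1)u_*$. Since $\sQ_0=\pm1$ on $I_j$,
\[
(\sP\mp r)u_j=\theta_j(D_1)M_0u_*+[\sP,\theta_j(D_1)]u_* .
\]
Hence, for $H^{-2}\le\delta_j\le H^2$, the function $u_j$ is negligible, with any polynomial weight, outside
\begin{equation}\label{where}
\{|x_1|\le R^C+R/\delta_j\}\cup\{|x_1-L|\le R/\delta_j\}.
\end{equation}
The same argument applies to all derivatives of $u_j$. Moreover $u_j$ is negligible for $|x'|\ge R^C/\mu$, and its $x'$-derivatives cost $R^C\mu$, because $x'$ and $D'$ commute with $M_0$.

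Let $\rho=R^{C_1}$ with $C_1$ large. Call $j$ \emph{low} if $\rho/H\le|\xi_1|\le N/\rho$ on $I_j$. If $\rho^2\mu\le1$, call $j$ \emph{high} if $N/\rho<\xi_j\le N/(\rho\mu)$ and $|\xi_1-N|\ge\rho\mu N$ on $I_j$. If $\rho^2\mu>1$, no index is high. Put
\begin{equation}\label{good}
J^{-1}u'=\sum_{j\text{ low}}u_j+\Theta(x_1/L)\sum_{j\text{ high}}u_j .
\end{equation}

We first estimate what was discarded.
\begin{itemize}
\item The frequencies $|\xi_1|\lesssim\rho/H$ carry squared norm $\la\gamma^2/H$. To see this, use \eqref{point} to bound $u_*$ in $L^1$ on $|x_1|\le H$ and in $L^2$ elsewhere.
\item The discarded frequencies $|\xi_1|\gtrsim N/\rho$ carry squared norm $\la\gamma^2\mu/N$, by the bound on $\hat u_*$.
\item For high $j$ we have $\delta_j\gtrsim\mu N$ and $L\ge\rho^4$. By \eqref{where} and \eqref{point}, the part of $u_j$ near $x_1=L$ has squared norm $\la\gamma^2L^{-2}/(\mu N)\le\gamma^2\mu/N$. There are $O(\log H)$ such $j$.
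\end{itemize}
This gives the bound on $u''$.

Now let $V_j$ be one of the summands in \eqref{good}. Under $J$, a derivative in $x'$ acquires the extra term $\ell^{-1}(\nabla\alpha+x_1\nabla\ell)\partial_1$. On the relevant region $|\nabla\alpha|\la\mu$ and $|\nabla\ell|\lesssim\mu^2$. For low $j$ we have $|x_1|\la L+1/\xi_j$ there, and for high $j$ we have $|x_1|\la1$. So the $x'$-derivatives of $JV_j$ cost $R^C(\mu+\xi_j)$ and $R^C\mu\xi_j$, respectively. Up to a negligible error, the spectrum of $JV_j$ therefore lies in
\begin{align*}
&\{|\xi_1|\asymp\xi_j,\ \xi_1\text{ has the sign of }I_j,\ |\xi'|\le R^C(\mu+\xi_j)\}&&\text{for low }j,\\
&\{\operatorname{dist}(\xi_1,I_j)+|\xi'|\le R^C\mu\xi_j\}&&\text{for high }j.
\end{align*}
Here $C$ does not depend on $C_1$. In the low case $|\xi'|^2/N\lesssim R^{2C}\xi_j/\rho$. In the high case $\operatorname{dist}(I_j,\{0,N\})\gtrsim\rho\mu\xi_j$. In both cases $|\xi'|<\delta N$. So for large $C_1$ these sets lie inside $B$ if $I_j\subset(0,N)$, and outside $B$ otherwise. Thus $\Delta JV_j$ is negligible.
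\end{proof}

\begin{proof}[Proof of Proposition \ref{cell}]
In case (a), the functions $\phi$ in \eqref{rankone} satisfy $Q_0\phi=\phi$ up to a negligible error. In case (c), we have $P\psi=\psi$.

In case (b), take $\chi$ independent of $x_1$ everywhere and multiply it by $m(x_1/R)$. Here $\hat m\in C_c^\infty(1,2)$, and $m(t)=1+O(t^k)$ with $k\varepsilon>1$. This changes $P\Op(\chi)$ by $\la H^{-1}$ in trace norm. The new operator maps $\Ran Q$ and $\Ran Q_0$ to functions with spectrum in $\xi_1\ge1/R$. We may therefore multiply it on the left by $1-\Theta(RD_1)$ without changing the traces. After this, $Q_0\phi=\phi$ up to a negligible error, as in case (a).

Put $u=M_0^{-1}P\phi$ and $\tilde u=M_0^{-1}(\sP+r)\psi$. By \eqref{YM} and \eqref{resolvent}, it suffices to bound
\[
(1-r)\big\langle(\Delta+2r\Delta M^{-1}\Delta)u,\tilde u\big\rangle .
\]
By Lemma \ref{split}, this is $O(\gamma(1-r)\|u''\|\|\tilde u''\|)$ plus a negligible term. If $Q_0\phi=\phi$, then \eqref{gain} gives $2u=\phi+(1+r)M_0^{-1}\phi$, and $\phi$ itself is split by Lemma \ref{split} with $r=0$. If $P\psi=\psi$, then $\tilde u=(1+r)M_0^{-1}\psi$. In both cases $(1-r)(1+r)$ cancels one factor $\gamma$. The total is $\la\gamma^2\mu/N$, and \eqref{34} finishes the proof.
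\end{proof}

\section{Transversal case}

\subsection{Localized traces}
Let $A,B$ be smooth convex sets, possibly unbounded, for which all the chords $v,w$ are finite. Take $P=P_A$ and $Q=Q_{HB}$, and define
\[
\tau(\chi)=\Tr\big(\Op_H(\chi)Y\big).
\]
Since $Y=QYP$, this depends only on the restriction of $\chi$ to $A\times B$. For bounded sets $\tau(1)=\Tr g_s(S_{HA,B})$. If $d=1$, $A=B=(0,1)$ and $H=\kappa$, we write $\tau_\kappa$, and we allow $\kappa<0$. The one-dimensional approximation to $\tau$ is
\[
\Lambda(\chi)=H^{d-1}\iint_{\partial A\times\partial B}|\omega|\;\tau_{Hv\cdot w}\big(\Theta(t)\Theta(t')\chi(y+tv,\eta+t'w)\big),
\]
where $\tau_{Hv\cdot w}$ acts in the variables $(t,t')$.

For real $s$, both functionals have the following symmetries.
\begin{itemize}
\item They are invariant under $x=T\tilde x+x_0$, $\xi=\lambda T^{-\mathsf T}\tilde\xi+\xi_0$, with $H$ replaced by $\lambda H$.
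\item They are conjugated when $B$ and $\chi$ are replaced by $-B$ and $\bar\chi(x,-\xi)$. This comes from the map $u\mapsto\bar u$.
\item They are invariant under exchanging $(A,x)$ with $(B,\xi)$. This comes from the map $u\mapsto\bar{\hat u}$ followed by taking adjoints.
\end{itemize}
In particular, for real symbols each of the reflections $t\mapsto1-t$ and $t'\mapsto1-t'$ conjugates $\tau_\kappa$. Since $\Theta(t)+\Theta(1-t)=1$, we get
\begin{equation}\label{quarter}
\Re\tau_\kappa\big(\Theta(t)\Theta(t')\big)=\tfrac14T_{g_s}(|\kappa|).
\end{equation}

\begin{definition}
A symbol $\chi$ is transversal for $A,B$, with constants $\delta_0$ and $(C_k)$, if the following conditions hold.
\begin{itemize}
\item It is supported in the ball of radius $1/\delta_0$, and $\|\chi\|_{C^k}\le C_k$.
\item In the ball of radius $3/\delta_0$, both boundaries are graphs at scale $\delta_0$ with $C^k$ norms at most $C_k$.
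\item Suppose that $(y+tv,\eta+t'w)$ is within $\delta_0$ of $\operatorname{supp}\chi\cap\overline{A\times B}$ for some $t,t'\in[0,\frac23]$. Then both chords lie in the ball of radius $2/\delta_0$, and they meet the boundaries at angles at least $\delta_0$ at both ends.
\end{itemize}
The symbol is chord-constant if, for every $\eta\in\partial B$, the function $\chi(\cdot,\eta)$ is constant on each chord of $A$ parallel to $\nu(\eta)$.
\end{definition}

Let $a$ and $b$ be smooth defining functions, positive in $A$ and $B$, and equal to the signed distance near the boundaries.

\begin{proposition}\label{trans}
Let $\chi$ be transversal. For all real $s$ and all $H\ge1$, each of the quantities
\begin{enumerate}
\item $\tau(\chi)-\Lambda(\chi)$, provided that $\chi$ is chord-constant,
\item $H^{-1}\tau(\chi)$,
\item $\tau(ab\chi)$
\end{enumerate}
is $O(e^{0.98|s|}H^{d-1.71})$. The implied constant depends only on $d$, $\delta_0$ and $(C_k)$. The bounds for (2) and (3) also hold for $d=1$.
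\end{proposition}

\subsection{Proof of Proposition \ref{trans}}
Since $\|\Op_H(\chi)\|_1\lesssim H^d$, we have
\begin{equation}\label{crude}
|\tau(\chi)|+|\Lambda(\chi)|\lesssim e^{|s|/2}H^d\qquad(|\Im s|\le1).
\end{equation}
So we may assume that $H$ is large and $|s|\le4\log H$.

\emph{Removing the interior.} Split $\chi$ smoothly into the layer $|b|\lesssim R^3/H$, dyadic layers $b\asymp\beta$ with $R^3/H\le\beta\le R^{-3}$, and the part $b\gtrsim R^{-3}$. For the last part put $\beta=R^{-3}$.

In every piece except the first we may insert the factor $\Theta(|a|H\beta/R)$. Indeed, on $A\times B$ the complementary symbol is supported where $a\gtrsim R/(H\beta)$ and $b\gtrsim\beta$, and its $x$-derivatives cost $H\beta/R$. So its operator $Z$ satisfies $QPZ=Z$ up to a negligible error. As $g_s(1)=0$, the operator $YZ$ is negligible. The same argument applies to the one-dimensional symbols in $\Lambda$.

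\emph{Cutting into cells.} To each cell we attach a pair $(y_0,\eta_0)$ whose chords are transversal. We move it to the origin. We then choose dual linear coordinates in which the two tangent hyperplanes are $x_1=0$ and $\xi_1=0$. The chords lie on the first axes, and after conjugation if necessary both point in the positive direction. Finally we dilate so that the operator becomes $\Op$ and the chords have lengths $L$ and $N$ with $LN\asymp H$. We are then in the setting of Section 4, and $L$ is at our disposal. There are four cases.

\begin{enumerate}
\item[(i)] \emph{The layer $|b|\lesssim R^3/H$.} Cut in $\xi$ into cubes of side $R^3/H$. On each cube replace the factor $\chi(x,\xi)$ by $\chi(x,\eta_0)$, where $\eta_0\in\partial B$ is a nearby point. The error is $R^3/H$ times a bounded symbol of the same kind. Cut in $x$ into $O(1)$ thin cylinders parallel to $\nu(\eta_0)$, and let $y_0$ be an end of the central chord. With $L\asymp1$, these cells have type (b).

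\item[(ii)] \emph{The layers $R^3/H\le\beta\le H^{-1/2}$.} Take $L\asymp H\beta$ and $N\asymp1/\beta$. Cut in $x$ according to the nearest point of $\partial A$, using caps of diameter $\asymp\mu$ in the original units. Let $y_0$ be the centre of a cap. Then cut in $\xi$ into tubes parallel to $n(y_0)$, of width $R\beta\mu$. A tube meets the layer in at most two pieces, and each contains a point $\eta_0\in\partial B$ of its axis within distance $O(\beta)$. After dilation,
\[
|x_1|\lesssim R,\qquad|x'|\lesssim1/\mu,\qquad\xi_1\asymp1,\qquad|\xi'|\lesssim R\mu .
\]
These cells have type (a).

\item[(iii)] \emph{The layers $H^{-1/2}<\beta\le R^{-3}$.} Exchange the two sets and cut as in (ii), with $L\asymp1/\beta$, $N\asymp H\beta$ and tubes of width $R\mu/N$. Now $x_1-\alpha(x')\asymp1$ on the support, and $\xi_1$-derivatives cost $R^{-1}$. These cells have type (c).

\item[(iv)] \emph{The part $b\gtrsim R^{-3}$.} Exchange the two sets and use cubes and cylinders as in (i), with $L\asymp1$ and cubes of side $R^4/H$. The support is at distance $\gtrsim R^{-3}$ from the spatial boundary, and $\xi$-derivatives cost $R^{-4}$. These cells have type (c).
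\end{enumerate}

There are $O(H^{d-1}\log H)$ cells. Each contributes $\la e^{|s|/2}$ to $\tau$. On each of them $ab$ is $\la1/H$, with the derivative bounds of a cell symbol. This proves (2) and (3).

\emph{Comparison on one cell.} Let $\chi$ now denote a cell symbol, in the coordinates of Section 4. Write $\tau[I,N']$ for the one-dimensional functional of the intervals $I$ and $[0,N']$, and $A_{x'}$ for the section of $A$ over $x'$. Since $Y_0$ acts on each line separately,
\begin{equation}\label{model}
\Tr\Op(\chi)Y_0=\iint\tau[A_{x'},N/\ell(x')]\big(\chi(\cdot,x',\cdot,\xi')\big)\,dx'\,d\xi' .
\end{equation}
We claim that this differs from $\Lambda(\chi)$ by $\la e^{|s|}\mu/N$.

Suppose that $(x,\xi)=(y+tv,\eta+t'w)$ lies in the support of $\chi$, with $t,t'\le\frac23$. Transversality and convexity give
\[
|x-y|\lesssim\operatorname{dist}(x,\partial A),\qquad|\xi-\eta|\lesssim\operatorname{dist}(\xi,\partial B).
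\]
In cases (ii) and (iii) this forces $y$ to lie on the lower face $y_1=\alpha(y')$. In cases (i) and (iv) both faces may occur, but there $\mu\asymp1$. In all cases we obtain
\[
|y'|\la1/\mu,\quad|n'/n_1|\la\mu,\quad|\eta'|\la\mu,\quad|\nu-e_1|\la\mu/N,\quad|w_1-N|\la\mu N,\quad w_1\asymp N.
\]
So the relevant $(y',\eta')$ fill a set of measure $\la1$. In particular $|\Lambda(\chi)|\la e^{|s|/2}$.

Up to relative errors $\la\mu/N$, the measure in $\Lambda$ is $dy'\,d\eta'$, the number $|v_1|$ is $|A_{y'}|$, and $v\cdot w$ is $v_1w_1$. Map the chord $[y,y+v]$ affinely onto $A_{y'}$, sending $y$ to $y_1$. Up to an error $\la e^{|s|/2}\mu/N$, the integrand of $\Lambda$ becomes
\[
\tau[A_{y'},N']\big(\Theta(t)\,\chi(x_1,y',\xi_1,\eta'+\xi_1n'/n_1)\big),\qquad t=\frac{|x_1-y_1|}{|A_{y'}|},
\]
where $N'\asymp N$ and $|N'-N|\la\mu N$. The factor $\Theta(t')$ equals $1$, since $\xi_1\la1$.

By Lemma \ref{decay} and \eqref{rankone}, we can replace $N'$ by $N/\ell(y')$ at a cost $\la e^{|s|}\mu/N$. The functional then does not depend on $\eta'$, so integration in $\eta'$ removes the shift $\xi_1n'/n_1$. The factors $\Theta(t)$ from the two faces add up to $1$. We arrive at \eqref{model}, which proves the claim.

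By the claim and Proposition \ref{cell}, each cell contributes to $\tau-\Lambda$ an amount
\[
\la\min\big(e^{|s|}H^{-3/4},\,e^{|s|/2}\big)\le e^{0.975|s|}H^{-0.7125}.
\]
Summing over the cells and taking $\varepsilon$ small proves (1). \qed

\section{General case}

In this section we prove Theorem \ref{main}. Take $H=c$. For real $s$ put $\cR(\chi)=\Re(\tau(\chi)-\Lambda(\chi))$. This function of $s$ extends holomorphically to $|\Im s|\le1$. By \eqref{quarter},
\begin{equation}\label{R1}
\cR(1)=\Tr g_s(S_{cA,B})-\frac{c^{d-1}}4\iint|\omega|\,T_{g_s}(c|v\cdot w|).
\end{equation}

\subsection{Rescaling near the glancing set}
Extend $\omega$ to a neighbourhood of $\G$ as $\nabla a(x)\cdot\nabla b(\xi)$. On $\G$, the vector fields $\nu\cdot\partial_x$ and $n\cdot\partial_\xi$ annihilate $a$ and $b$. They send $\omega$ to $-k_A$ and $-k_B$. So
\[
Z=k_B\,\nu\cdot\partial_x-k_A\,n\cdot\partial_\xi
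\]
is a nowhere vanishing vector field tangent to $\G$. Put
\[
p_1=(2k_B/k_A^2)^{1/3},\qquad p_2=\big(k_B^2/(2k_A)\big)^{1/3},\qquad dm=2^{-1/3}(k_Ak_B)^{2/3}\delta(\omega).
\]
Thus $m$ is a measure on $\G$, and $(2\pi)^{-2/3}m(\G)=\Gamma$.

Fix $z\in\G$ and choose orthonormal coordinates centred at $z$ with $\nu=e_1$ and $n=e_2$. For small $\theta>0$ substitute
\begin{equation}\label{scale}
x=(\theta p_1X_1,\ \theta^2p_2X_2,\ \theta^{3/2}X''),\qquad\xi=(\theta^2\Xi_1/p_1,\ \theta\Xi_2/p_2,\ \theta^{3/2}\Xi'').
\end{equation}
This replaces $c$ by $H=c\theta^3$. As $\theta\to0$,
\[
\frac a{p_2\theta^2}\to X_2-X_1^2,\qquad\frac{p_1b}{\theta^2}\to\Xi_1-\Xi_2^2 .
\]
Here and below the convergence is in $C^\infty$ on bounded sets, uniformly in $z$. At the point $z$ we have $dm=\theta^{3d-5}\,d\Xi_2\,dX''\,d\Xi''$.

For $(x,\xi)$ near $\G$, let $x^*$ be the point where $a$ is largest on the line $x+\R\nabla b(\xi)$. Let $\pi(x,\xi)$ be the point of $\G$ nearest to $(x^*,\xi)$. Put
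\[
\zeta=\frac{a(x^*)}{p_2(\pi)}+p_1(\pi)\,b(\xi).
\]
Both $\pi$ and $\zeta$ are smooth and constant along these lines. On $\overline{A\times B}$ we have $\zeta\asymp a+b+\omega^2$. In the coordinates \eqref{scale}, with $p=X_1+\Xi_2$,
\[
\zeta/\theta^2\to\zeta_0:=(X_2-X_1^2)+(\Xi_1-\Xi_2^2)+p^2=X_2+\Xi_1+2X_1\Xi_2 .
\]

Next we localize along $\G$. Cover $\G$ by finitely many charts $(t_i,z_i)\in\R\times\R^{2d-4}$ in which $Z=\partial_{t_i}$. Let $m_i$ be the density of $m$ in the $i$-th chart, and let $\psi_i$ be a subordinate partition of unity. Let $\varphi$ be a bump function with small support and integral $1$. Define functions on $\G$ by
\[
\varphi_{\theta,z}=\sum_i\frac{\psi_i}{m_i(z)}\,\varphi\Big(\frac{t_i-t_i(z)}\theta,\ \frac{z_i-z_i(z)}{\theta^{3/2}}\Big).
\]
Then $\theta^{5-3d}\int\varphi_{\theta,z}\,dm(z)=1$.

At $z$, the differential of $\pi$ annihilates $\partial_{x_1}$. The differential of $z_i\circ\pi$ also annihilates $Z$, and hence $\partial_{\xi_2}$. By Taylor's formula, $\varphi_{\theta,z}\circ\pi$ converges in the coordinates \eqref{scale} to a compactly supported function of $(\Xi_2,X'',\Xi'')$. By the formula for $dm$ at $z$, this limit has integral $1$.

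Let $\theta_j=2^jc^{-1/3}$ for $0\le j\le j_*$, where $\theta_{j_*}$ is comparable to a small fixed constant. Put $\vartheta_0=\Theta$ and $\vartheta_j(t)=\Theta(t)-\Theta(4t)$ for $j\ge1$. Define
\[
\chi_{j,z}=\vartheta_j(\zeta/\theta_j^2)\;\varphi_{\theta_j,z}\circ\pi .
\]
These symbols are chord-constant, and on $A\times B$
\begin{equation}\label{partition}
1=\sum_{j=0}^{j_*}\theta_j^{5-3d}\int_\G\chi_{j,z}\,dm(z)+\big(1-\Theta(\zeta/\theta_{j_*}^2)\big).
\end{equation}
The last symbol, extended by $1$ away from $\G$, is transversal and chord-constant.

In the coordinates \eqref{scale} with $\theta=\theta_j$ we have $H=8^j$. The restriction of $\chi_{j,z}$ to $A\times B$ has uniformly bounded support and derivatives, so we may multiply it by a fixed cutoff. We check that it is uniformly transversal for $j\ge1$.

Positive curvature gives $|v|\asymp|w|\asymp|\omega(y,\eta)|$ in the original coordinates. It also gives $a(y+tv)\gtrsim t|v|^2$ and $b(\eta+t'w)\gtrsim t'|w|^2$ for $t,t'\le\frac23$. If $(y+tv,\eta+t'w)$ lies in a bounded rescaled set, then $t|v|+t'|w|\lesssim\theta$. Hence $|\omega(y,\eta)|\lesssim\theta$, and both chords stay in a bounded rescaled set. For the limiting sets, with $p$ evaluated at $(y,\eta)$,
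\begin{equation}\label{chords}
\begin{gathered}
v=-2p\,(1,-2\eta_2,0),\qquad w=-2p\,(-2y_1,1,0),\qquad v\cdot w=-8p^3,\\
\zeta_0(y+tv,\eta+t'w)=p^2(1+8tt').
\end{gathered}
\end{equation}
So $\zeta_0\asymp1$ forces $|p|\asymp1$. This gives transversality in the limit, and therefore for all small $\theta$.

Proposition \ref{trans} and \eqref{partition} now give
\begin{equation}\label{series}
c^{5/3-d}\cR(1)=\sum_{j=0}^{j_*}\int_\G8^{j(5/3-d)}\cR(\chi_{j,z})\,dm(z)+O(e^{0.98|s|}c^{-0.04}),
\end{equation}
and the $j$-th integrand is $O(e^{0.98|s|}8^{-0.04j})$. For $j=0$ this bound follows from $\|Y\|\lesssim e^{|s|/2}$ alone, because $H=1$ and the chords are bounded.

Fix $j$ and $z$, and let $c\to\infty$. The rescaled projections $P$ and $Q$ converge strongly, and hence so does $Y$. The operators $\Op_H(\chi_{j,z})$ converge in trace norm, and the chords converge. So $\cR(\chi_{j,z})$ tends to the corresponding quantity for the limiting sets.

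\subsection{Case of two parabolas}
The limiting sets do not involve $X''$ and $\Xi''$. Integrating these variables out gives a factor $H^{d-2}$. We are left with the planar sets
\[
A=\{x_2>x_1^2\},\qquad B=\{\xi_1>\xi_2^2\}.
\]
For these sets, and for $\varphi\in C_c^\infty(\R)$ with integral $1$, define
\[
\cR_H(\vartheta)=H^{-1/3}\,\cR\big(\vartheta(\zeta_0)\varphi(\xi_2)\big).
\]
The affine symmetries
\[
x\mapsto(x_1+t,\ x_2+2tx_1+t^2),\qquad\xi\mapsto(\xi_1-2t\xi_2+t^2,\ \xi_2-t)
\]
preserve $A$, $B$ and $\zeta_0$. So the right-hand side is a translation-invariant distribution in $\varphi$, and $\cR_H(\vartheta)$ does not depend on $\varphi$. By scaling, $\cR_H(\vartheta)=\cR_1(\vartheta(H^{-2/3}\,\cdot\,))$. The limit of the sum in \eqref{series} therefore telescopes, and dominated convergence gives
\begin{equation}\label{limit}
\lim_{c\to\infty}c^{5/3-d}\cR(1)=m(\G)\lim_{H\to\infty}\cR_H(\Theta).
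\end{equation}
The last limit exists along all real $H$, since Proposition \ref{trans} shows that
\begin{equation}\label{incr}
\cR_H(\Theta)-\cR_{H'}(\Theta)=O(e^{0.98|s|}H^{-0.04})\qquad(H\le H'\le8H).
\end{equation}

\begin{lemma}\label{parabola}
Put
\[
\Psi_\Sigma(g)=\int_\R\Theta(-\sigma/\Sigma)\Big[\Tr g(K_\sigma)-\tfrac121_{\sigma<0}\,T_g\big(\tfrac4\pi|\sigma|^{3/2}\big)\Big]d\sigma .
\]
For real $s$ and $\Sigma=(2\pi H)^{2/3}$ we have
\[
\cR_H(\Theta)=(2\pi)^{-2/3}\Psi_\Sigma(g_s)+O(e^{0.98|s|}H^{-0.04}).
\]
\end{lemma}
\begin{proof}
We compute $\Lambda$ and $\tau$ up to errors $O(e^{0.98|s|}H^{0.29})$.

The measure in $\Lambda$ is $2|p|\,dp\,d\eta_2$. By \eqref{chords}, after integration in $\eta_2$,
\[
\Lambda\big(\Theta(\zeta_0)\varphi\big)=H\int_\R2|p|\;\tau_{-8Hp^3}\big(\Theta(t)\Theta(t')\Theta(p^2(1+8tt'))\big)\,dp .
\]
The difference $\Theta(p^2(1+8tt'))-\Theta(p^2)$ is divisible by $tt'$ and vanishes unless $|p|\asymp1$. By Proposition \ref{trans}(3) with $d=1$, we may discard it. By \eqref{quarter}, the real part of what remains is
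\begin{equation}\label{Lam}
\frac H2\int_0^\infty\Theta(I)\,T_{g_s}(8HI^{3/2})\,dI .
\end{equation}

For $\tau$, take $\vartheta\in C_c^\infty(\R)$ equal to $\Theta$ on $[-1,\infty)$. Consider the self-adjoint operator $\hat\zeta=x_2+(D_1+2x_1D_2)/H$. Solving the transport equation shows that $e(t\hat\zeta)$ has the symbol
\[
e\big(t\zeta_0+t^2p/H+t^3/(3H^2)\big).
\]
Hence $\vartheta(\hat\zeta)\varphi(D_2/H)=\Op_H(\tilde\vartheta\varphi)$, where $\tilde\vartheta$ is the integral of this symbol against $\hat\vartheta(t)$.

On $A\times B$ we have $p^2\le\zeta_0$. Expanding in $1/H$, we see that $\tilde\vartheta-\vartheta(\zeta_0)$ is $O(1/H)$ there, with all derivatives. Away from $\zeta_0\in\operatorname{supp}\Theta'$ it is negligible and rapidly decreasing. So $(\tilde\vartheta-\vartheta(\zeta_0))\varphi$ is $H^{-1}$ times a transversal symbol, plus a negligible one. By Proposition \ref{trans}(2), we may replace $\tau(\Theta(\zeta_0)\varphi)$ by $\Tr\big(\vartheta(\hat\zeta)\varphi(D_2/H)Y\big)$.

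Now apply the unitary map $u\mapsto e(H(x_1y+x_1^3/3))\,u(x_1,y+x_1^2)$, followed by the Fourier transform in $x_1$ with dual variable $HI$. Then $\hat\zeta$ becomes multiplication by $I$. The two projections act on each fibre as
\[
P=1_{y>0},\qquad Q=1_{(-\infty,I)}\big(y+H^{-2}D_y^2\big).
\]
So the fibre of $PQP$ is unitarily equivalent to $K_{-\Sigma I}$.

The operator $\varphi(D_2/H)$ becomes $\varphi(D_y/H-x_1)$. Its operator-valued kernel in the variable $HI$ is bounded and strongly continuous, and equals the identity on the diagonal. The fibres of $Y$ are continuous in trace norm. Therefore
\begin{equation}\label{tau}
\Tr\big(\vartheta(\hat\zeta)\varphi(D_2/H)Y\big)=H\int_\R\vartheta(I)\Tr g_s(K_{-\Sigma I})\,dI .
\end{equation}
We may replace $\vartheta$ by $\Theta$, because $\Tr K_\sigma^{1/2}$ decays rapidly. Subtracting \eqref{Lam} from \eqref{tau} and putting $\sigma=-\Sigma I$ proves the lemma.
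\end{proof}

\subsection{Proof of Theorem \ref{main}}
By \eqref{limit} and Lemma \ref{parabola},
\[
c^{5/3-d}\cR(1)\to\Gamma\lim_{\Sigma\to\infty}\Psi_\Sigma(g_s)\qquad(s\in\R).
\]
Apply Lemma \ref{three} to each term of \eqref{series}, using \eqref{crude}. Apply it also to the increments $\Psi_\Sigma(g_s)-\Psi_{\Sigma'}(g_s)$, using \eqref{incr} and Lemma \ref{parabola}. It follows that $c^{5/3-d}\cR(1)$ and $\Psi_\Sigma(g_s)$ are $O(e^{0.98|s|})$ in a fixed strip around $\R$, uniformly in $c$ and $\Sigma$. By Vitali's theorem both converge locally uniformly in that strip.

Integrate against the measure from Lemma \ref{cauchy}. We find that $\Psi_\infty(g)=\lim\Psi_\Sigma(g)$ exists, and by \eqref{R1}
\[
\Tr g(S_{cA,B})=\frac{c^{d-1}}4\iint|\omega|\,T_g(c|v\cdot w|)+c^{d-5/3}\big(\Gamma\Psi_\infty(g)+o(1)\big).
\]

Insert $T_g(\kappa)=U(g)\log\kappa+V(g)+E_g(\kappa)$. The first two summands give the second and third terms of the theorem. For $E_g$, note that $|v\cdot w|\asymp|\omega|^3$ everywhere, and that near $\G$
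\[
|v\cdot w|=\frac{4|\omega|^3}{k_Ak_B}\,(1+O(\omega)).
\]
Use $\omega$ as a coordinate transverse to $\G$, and substitute $\sigma=(\pi c/(k_Ak_B))^{2/3}\omega^2$. By \eqref{Eg} and dominated convergence,
\[
\frac{c^{2/3}}4\iint|\omega|\,E_g(c|v\cdot w|)\to\frac\Gamma2\int_0^\infty E_g\big(\tfrac4\pi\sigma^{3/2}\big)\,d\sigma .
\]
Comparing with \eqref{defA}, we see that
\begin{equation}\label{APsi}
\A(g)=\Psi_\infty(g)+\frac12\int_0^\infty E_g\big(\tfrac4\pi\sigma^{3/2}\big)\,d\sigma .
\end{equation}
Adding $f(1)\Tr S_{cA,B}=c^d|A||B|f(1)$ finishes the proof. \qed

\section{Computation of the Airy coefficient}

\begin{proof}[Proof of Theorem \ref{painleve}]
Let $z=e^s-1$ and $y=y_s$, let $F$ be as in Theorem \ref{TW}, and put $u=F''=zy^2$. Integrating the differential equation from $+\infty$ gives $F'=-z(y'^2-\sigma y^2+zy^4)$. Hence
\begin{equation}\label{sigmaform}
u'^2=4u(\sigma u-F'-u^2),\qquad u''=4\sigma u-2F'-6u^2 .
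\end{equation}
These two equations imply
\[
(\sigma u'-u-4\sigma^2F')'=-10\sigma F'-6\sigma u^2,\qquad(uu'+3F'^2)'=8\sigma u^2-10u^3 .
\]
Therefore
\begin{equation}\label{exact}
F=\tfrac34u^3+\Omega',\qquad\Omega=\sigma F+\tfrac1{10}(\sigma u'-u-4\sigma^2F')+\tfrac3{40}(uu'+3F'^2).
\end{equation}

We need the behaviour of $u$ and $F'$ as $\sigma\to-\infty$. Since $F'$ is monotone, Theorem \ref{TW} gives $F'=O(|\sigma|^{1/2})$. By \eqref{sigmaform}, $|\sigma u|-u^2\le|F'|$. So for large $|\sigma|$ either $|u|\lesssim|\sigma|^{-1/2}$ or $|u|\ge|\sigma|/2$. By continuity the same alternative holds throughout, and the second one contradicts the bound on $F'$. Thus $u=O(|\sigma|^{-1/2})$, and $u^3$ is integrable. Taking difference quotients with step $|\sigma|^{-1/2}$ in Theorem \ref{TW} now gives
\[
F'=-\frac s\pi|\sigma|^{1/2}+O\Big(\frac{\log|\sigma|}{|\sigma|}\Big),\qquad F'^2=\frac{s^2}{\pi^2}|\sigma|+o(1).
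\]

Call a function of $\Sigma$ \emph{pure} if it is a linear combination of $\Sigma^{5/2}$, $\Sigma\log\Sigma$ and $\Sigma$, plus $o(1)$. We claim that $\int\Theta(-\sigma/\Sigma)\Omega'\,d\sigma$ is pure. In the terms that are linear in $F$, move all derivatives off $F$ and insert Theorem \ref{TW}. The term $uu'=(u^2/2)'$ contributes $o(1)$. The term $F'^2$ contributes a multiple of $\Sigma$ plus $o(1)$. This proves the claim.

The same argument, applied to the part of \eqref{exact} that is linear in $z$, shows that $\int\Theta(-\sigma/\Sigma)\Tr K_\sigma\,d\sigma$ is pure. The integral of the terms subtracted in \eqref{defA} is also pure. Since $\Tr f_s(K_\sigma)=F-s\Tr K_\sigma$, the integral in \eqref{defA} equals $\frac34\int u^3$ plus a pure function. That integral converges, so the pure function tends to $0$. This proves the formula for $\A(f_s)$.

For the entropy we use the standard identity
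\[
h(\lambda)=\int_\R\frac{f_s(\lambda)}{4\sinh^2(s/2)}\,ds,
\]
which underlies the relation between entropy and counting statistics in \cite{KL}. We showed that $\Psi_\Sigma(g_s)$ and the integral in \eqref{APsi} are holomorphic and $O(e^{0.98|s|})$ in a strip. They vanish at $s=0$. So for $f_s$ both are $O(\min(s^2,1)e^{0.98|s|})$, uniformly in $\Sigma$. Dominated convergence gives the formula for $\A(h)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cumulant}]
Let $z>0$ and $\sigma\le-1$. Then $|\sigma|y_s^2\le|F'(\sigma)|/z$. By convexity,
\[
|\sigma F'(\sigma)|\le F(2\sigma)\le z\Tr K_{2\sigma}.
\]
So $y_s^2\lesssim|\sigma|^{-1/2}$ uniformly in $s>0$. By dominated convergence, $\int y_s^6\to\int\Ai^6$ as $s\downarrow0$. Hence
\[
\A(f_s)=\tfrac34s^3\int_\R\Ai^6+o(s^3).
\]
The limit defining $\A(f_s)$ is locally uniform for complex $s$ near $0$, so we may compare Taylor coefficients in
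\[
f_s(\lambda)=\tfrac{s^2}2\lambda(1-\lambda)+\tfrac{s^3}6\lambda(1-\lambda)(1-2\lambda)+\cdots .
\]
This gives $\A(\lambda-\lambda^2)=0$ and $\A(\lambda(1-\lambda)(1-2\lambda))=\frac92\int\Ai^6$. The expressions \eqref{UV} are even in $s$, so $U$ and $V$ vanish on this cubic polynomial. It remains to apply Theorem \ref{main}.
\end{proof}

\end{document}
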